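\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\HH}{\mathbb H}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\CELL}{\mathcal C}
\newcommand{\HALF}{\mathcal H}
\newcommand{\CORE}{\mathcal K}
\newcommand{\EXC}{\mathcal E}
\newcommand{\ph}{\varphi}
\title{The classification and the volume spectrum of\linebreak ideal right-angled hyperbolic four-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
The two smallest volumes of entirely ideal right-angled hyperbolic
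four-polytopes are known to be $4\pi^2/3$ and $8\pi^2/3$. We prove that
the $n$th smallest volume is $4\pi^2n/3$ for every $n$. This follows from
a complete classification: every such polytope has a unique tiling by
regular ideal 24-cells, halves of 24-cells, and copies of one further
block with $144$ facets. For $n\le24$ only whole 24-cells occur. For
$n=25$ there is exactly one other polytope.
\end{abstract}

\section{Introduction}

Right-angled polytopes with all vertices at infinity are plentiful in
$\HH^3$, and there are none in $\HH^n$ for $n\ge5$~\cite{K3}. In
dimension four the regular ideal 24-cell is an example, and gluing
copies of it gives infinitely many more. One would like to know which
other examples exist and which volumes they have.

Gauss--Bonnet shows that the volume is a multiple of $\pi^2/3$.
Kolpakov proved that the least volume is $4\pi^2/3$, attained only by
the 24-cell~\cite{K1}, and that the next is $8\pi^2/3$, attained only by
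its double~\cite[Theorem~1.2]{K2}. The present paper determines all
the volumes, together with the structure of every polytope attaining
them.

\subsection{Main results}

Polytopes are convex, have finitely many facets, and have finite
volume. A polytope is \emph{entirely ideal} if it has no finite vertex.
We use three right-angled \emph{blocks}, constructed in
Section~\ref{sec:blocks}. The first is the regular ideal 24-cell
$\CELL$. The second is the \emph{half-cell} $\HALF$, cut from $\CELL$ by
the hyperplane of symmetry midway between two opposite vertices; its new
facet is a rhombic dodecahedron $D$. The third is the \emph{core}
$\CORE$, which has $144$ facets, $24$ of them isometric to $D$. Attaching
a half-cell to each of these gives an entirely ideal right-angled
polytope $\EXC$.

\begin{theorem}[The volume spectrum]\label{thm:spectrum}
The volumes of entirely ideal right-angled hyperbolic four-polytopes
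are exactly the numbers
\[
 \frac{4\pi^2}{3}\,n,\qquad n=1,2,3,\dots
\]
For $n\le24$, the polytopes with this volume are the convex unions of
$n$ cells of the tessellation of $\HH^4$ by $\CELL$. In particular the
third volume is $4\pi^2$, and exactly three polytopes attain it.
For $n=25$ the only further polytope is $\EXC$.
\end{theorem}

\begin{theorem}[Classification]\label{thm:tiling}
A polytope in $\HH^4$ is entirely ideal and right-angled if and only if
it has a face-to-face decomposition into copies of $\CELL$, $\HALF$ and
$\CORE$ in which every facet of type $D$ is shared by two blocks, at
least one of them a core. This decomposition is unique.
\end{theorem}

\begin{corollary}\label{cor:arithmetic}
The reflection group of such a polytope is arithmetic if and only if
no core occurs. Thus $\EXC$ is the unique nonarithmetic example of least
volume, and this volume is $100\pi^2/3$.
\end{corollary}

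\subsection{Outline of the proof}

Fix an interior point of the polytope. We tile the facets one at a time,
in decreasing order of distance from that point. There are three stages.
\begin{enumerate}
\item When a facet is reached, its untiled faces are all close to the
projection of the point. We show that the tilings of its other faces
extend to the whole facet. This three-dimensional statement is
Proposition~\ref{prop:facet}, proved in
Sections~\ref{sec:conflict}--\ref{sec:facet}.
\item That proposition requires the interior walls of the earlier tilings
to pass close to the point. If one does not, we show that the farthest
one cuts through the whole polytope (Section~\ref{sec:cut}).
\item If no cut arises, the polytope is $\CELL$ or $\EXC$. Otherwise the cut
gives two smaller polytopes, whose tilings fit together by a uniqueness
lemma (Section~\ref{sec:recognition}).
\end{enumerate}
The volumes are computed in the last section. No machine computation is
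used.

\subsection{Previous work}

We use the volume formula of~\cite{K1}: an entirely ideal right-angled
four-polytope with $f_0$ vertices and $f_3$ facets has volume
$(f_0-f_3+4)\pi^2/3$. The closest structure theorem
is~\cite[Theorem~1.3]{K2}, which gives a chain of 24-cells when every
facet is an octahedron or a doubled octahedron. From that paper we take
the ideas of assembling interior faces of facets into a cutting
hyperplane and of recognizing a polytope facet by facet. Our height
estimate is the farthest-facet projection of~\cite[Lemma~6]{K3}, applied
here to every facet in turn.

Gluing incommensurable arithmetic pieces to obtain nonarithmetic groups
is due to Gromov and Piatetski-Shapiro~\cite{GPS}; see Vinberg~\cite{V15}
for reflection groups. The polytope $\EXC$ is a hybrid of this kind. Its
core comes from the form $-5x_0^2+x_1^2+\dots+x_4^2$, a member of the
family studied by Mark~\cite{Mark}. The encoding of horospheres by null
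vectors follows Penner~\cite{Penner}. In dimension three, tiling theorems
for \emph{arithmetic} ideal right-angled polyhedra are given
in~\cite{ADFKW}.

\section{The three blocks}\label{sec:blocks}

We work in Lorentz space of signature $(-,+,\dots,+)$ and put
$\ph=(1+\sqrt5)/2$. A \emph{wall} of a polytope is the outward unit
normal $n$ of a facet, so that $\ip{\cdot}{n}\le0$ on the polytope. The
same letter denotes the hyperplane and the facet. We use the following
standard facts; see~\cite{V85}.
\begin{itemize}
\item[(V1)] Distinct walls of a right-angled polytope have product $0$
if the facets are adjacent, and product at most $-1$ otherwise. They are
\emph{tangent}, with product $-1$, exactly when they are opposite at an
ideal vertex. Conversely, finitely many unit vectors with such products
and with a common interior point are the walls of a right-angled
polyhedral set. Its facet $n$ is cut out by the walls orthogonal to $n$.
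In dimension at least three it has finite volume if all its facets do.
\item[(V2)] A vector having nonpositive product with every wall of a
polytope is zero or future causal.
\item[(V3)] Two right-angled polytopes on opposite sides of a common
facet form a right-angled polytope.
\end{itemize}
A future null vector $x$ denotes both an ideal point and the horosphere
$\ip{\cdot}{x}=-1$. Walls with $n+n'=\ell x$ are at distance $\ell$ on
this horosphere. Two horospheres touch when $\ip xy=-2$.

Let $r$, $a$ and $b$ run through the coordinate permutations of
\[
 (\pm1,\pm1,0,0),\qquad(\pm2,\pm1,\pm1,0),\qquad
 (\pm1,0,0,0)\text{ and }\tfrac12(\pm1,\pm1,\pm1,\pm1),
\]
respectively. The Weyl group of $F_4$ is transitive on each family.
The walls of $\CELL$ are the vectors $(1,r)$, and its facets are regular
ideal octahedra $O$, with triangular faces $\Delta$. We choose the
horospheres on which the cusp sections are unit cubes.

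The half-cell $\HALF$ is the part of $\CELL$ with nonnegative first
spatial coordinate. Its six facets with $r_1=1$ are octahedra meeting at
the \emph{apex} $(1,e_1)$. Its twelve facets with $r_1=0$ are
half-octahedra $H$, and its last facet is $D$. The faces of $H$ are two
adjacent triangles, four half-triangles $\tau$, and a rhombus with two
ideal vertices.

\begin{lemma}\label{lem:core}
The vectors $(\sqrt5,a)$, $(3,\sqrt5\,r)$ and $(2,\sqrt5\,b)$ are the walls
of a right-angled polytope $\CORE$. The corresponding facets are $96$
copies of a polyhedron $K$, $24$ copies of $O$ and $24$ copies of $D$.
No two of the last $48$ facets are adjacent.
\end{lemma}
\begin{proof}
The vectors have norm one. The products of distinct ones are
\begin{gather*}
 a\cdot a'-5,\qquad \sqrt5(a\cdot r-3),\qquad \sqrt5(a\cdot b-2),\\
 5r\cdot r'-9,\qquad 5r\cdot b-6,\qquad 5b\cdot b'-4.
\end{gather*}
Each is zero or at most $-1$, and the last three never vanish. The
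neighbors of $(3,\sqrt5\,r)$ are eight vectors with the Gram matrix of
$O$. Those of $(2,\sqrt5\,e_1)$ have $a=2e_1+r$ with $r_1=0$, and have the
Gram matrix of $D$. The neighbors of the wall with $a=(2,1,1,0)$ are
\[
\begin{array}{ll}
 A_1,A_2,A_3:& a=(2,1,0,1),\ (2,1,0,-1),\ (1,2,1,0),\\
 B_1,B_2,B_3:& a=(2,0,1,1),\ (2,0,1,-1),\ (1,1,2,0),\\
 S,T:& r=(1,1,0,0),\ (1,0,1,0),\\
 Q_1,Q_2,Q_3:& b=\frac12(1,1,1,-1),\ \frac12(1,1,1,1),\ (1,0,0,0).
\end{array}
\]
Here $B_i-A_i$ does not depend on $i$. For $i\ne j$ we have
\begin{equation}\label{eq:gram}
\begin{gathered}
 \ip{A_i}{A_j}=-1,\qquad\ip{A_i}{B_i}=0,\qquad\ip{A_i}{B_j}=-2,\\
 \ip S{A_i}=0,\qquad\ip S{B_i}=-\sqrt5,\qquad\ip ST=-4,\\
 \ip{Q_i}{A_j}=0,\quad\ip{Q_i}{A_i}=-\sqrt5,\quad
 \ip{Q_i}S=-1,\quad\ip{Q_i}{Q_j}=-\tfrac32,
\end{gathered}
\end{equation}
and the symmetry $A_i\leftrightarrow B_i$, $S\leftrightarrow T$ gives the
other products. Thus $S,T$ are ideal triangles and the $Q_i$ are rhombi.
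The face $A_1$ is a quadrilateral $\kappa$ with sides $S,Q_2,B_1,Q_3$. It
has two ideal vertices on $S$, and a compact \emph{base} on $B_1$. The
other $A_i$ and the $B_i$ are congruent to it. Now (V1) applies, first to
$K$ and then to $\CORE$.
\end{proof}

For $\{i,j,k\}=\{1,2,3\}$, the ideal vertices of $K$ are
$x_k=A_i+A_j$ and $y_k=B_i+B_j$. We use these horospheres for $K$ and
$\CORE$; on the facets $O$ and $D$ they agree with the earlier ones. Let
$H_k$ be the half-octahedron attached to $K$ along $Q_k$. Its triangles
have walls
\[
 S_k=Q_k+\tfrac12x_k,\qquad T_k=Q_k+\tfrac12y_k,
\]
and its other two ideal vertices are $A_i+T_k=B_i+S_k$ for $i\ne k$.
The union $G=K\cup H_1\cup H_2\cup H_3$ is entirely ideal. We have
\begin{equation}\label{eq:gramG}
\begin{gathered}
 S+Q_k=\tfrac{\sqrt5}2x_k,\qquad S+S_k=\ph x_k,\qquad\ip{S_k}{B_i}=-1,
 \qquad\ip{S_k}{T_i}=-3-\sqrt5,\\
 \ip{S_k}{A_k}=\ip{S_k}T=-1-\sqrt5,\qquad
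 \ip{S_k}{B_k}=\ip{S_k}{S_i}=-2-\sqrt5 .
\end{gathered}
\end{equation}
The ends of the edge $A_2\cap B_2$ of $G$ are $u=B_2+S_3$ and
$\bar u=B_2+S_1$. They satisfy
\begin{equation}\label{eq:ends}
 \ip u{y_3}=-2,\qquad \ip u{\bar u}=\ip{\bar u}{y_3}=-2\ph^2,\qquad
 u-\bar u=\ph(A_1-A_3).
\end{equation}
This notation will be used for any copy of $K$, labelled as convenient.

\section{Tilings and their uniqueness}\label{sec:tilings}

In each dimension there are three tiles, two of which have
\emph{special} facets.
\begin{center}
\begin{tabular}{cll}
\toprule Dimension&Tiles&Special facets\\\midrule
4&$\CELL,\ \HALF,\ \CORE$&copies of $D$\\
3&$O,\ H,\ K$&rhombi\\
2&$\Delta,\ \tau,\ \kappa$&sides lying on a rhombus of $H$ or $K$\\
\bottomrule
\end{tabular}
\end{center}
All other facets are \emph{ordinary}. We call $\tau,\kappa,H,K$
\emph{marked}. A tile is \emph{golden} at an ideal vertex lying on one of
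its special facets, and \emph{plain} at its other ideal vertices. If a
face $A$ of $H$ or $K$ is golden at $x$, then $x-A$ is the wall of another
face, which is its mirror image.

By their symmetries, a tile of a given type is determined by one marked
or special facet and the side on which it lies. The same holds for $O$,
$D$ and $\CELL$ with any facet.

A \emph{tiling} of a polytope is a finite face-to-face decomposition into
tiles with two properties. First, adjacent tiles induce the same
horospheres and special faces on their common facet; in dimension four
this is automatic. Second, every special facet is also a special facet of
another tile, and at least one of the two is $\kappa$, $K$ or $\CORE$.

A tiling induces tilings of the facets. Four tiles surround each interior
face of codimension two, so each interior facet extends to a hyperplane
section made of facets of tiles. A tiled polytope is right-angled. It is
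entirely ideal because all finite vertices of tiles lie on special facets.

In a tiled polygon the marked tiles form chains
$\Gamma_m=\tau\kappa^m\tau$, with $m\ge1$, joined along special sides;
see Figure~\ref{fig:chain}. The ordinary sides make up complete
geodesics, which we call \emph{lines}. A line with ends $x,y$ is a
\emph{unit} line if $\ip xy=-2$. Otherwise it is the \emph{long} line
through the bases of some $\Gamma_m$, and $\ip xy=-2\ph^{2m}$. This follows
from \eqref{eq:ends}, because the two horocycles pass through the finite
vertices of the tiles $\tau$. The tile on one side of a unit line is
determined by the set of ends at which it is golden.

At a vertex, the lines divide the horocyclic arc into \emph{segments}.
A segment is either one plain corner, of length $1$, or two golden
corners, of total length $\ph$ or $\sqrt5$. Hence
\begin{equation}\label{eq:widths}
 \text{the distance between two lines at a vertex lies in }
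 \{1,\ph\}\cup[2,\infty).
\end{equation}

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=3]
 \draw[gray] (-.2,0)--(1.85,0);
 \draw[thick] (0,0)--(0,1.15) (1.618,0)--(1.618,1.15);
 \draw[very thick,blue!65!black] (1,0) arc (0:180:.5);
 \draw[thick] (1.618,0) arc (0:180:.309);
 \draw[dashed,thick,red!70!black] (.5,.5)--(.5,1.15);
 \draw[dashed,thick,red!70!black] (1.618,0) arc (0:131.8:.4472);
 \node[below] at (0,0) {$0$};\node[below] at (1,0) {$1$};
 \node[below] at (1.618,0) {$\ph$};
 \node at (.25,.8) {$\tau$};\node at (1.08,.8) {$\kappa$};
 \node at (1.08,.33) {$\tau$};
\end{tikzpicture}
\caption{The chain $\Gamma_1$ in the upper half-plane, with a golden
vertex at infinity. The special sides are dashed, and the long line joins
$0$ to $1$.}
\label{fig:chain}
\end{figure}

\begin{lemma}\label{lem:rational}
If a polygon is tiled by triangles, then every tiling with the same
horocycles at the ends of one side coincides with this tiling.
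\end{lemma}
\begin{proof}
Place that side at $(0,\infty)$, with the horocycle at height one. All
vertices are then rational. A marked tile on this side is golden at one
end, say at $\infty$. The next line at $\infty$ would end at $\ph$ or
$\sqrt5$. So the tile is a triangle. Remove it and continue.
\end{proof}

\begin{lemma}\label{lem:unique}
A polytope of dimension three or four has at most one tiling.
\end{lemma}
\begin{proof}
Consider two tilings in dimension three. By Euler's formula some face is
a triangle, and the horospheres at its vertices agree. Moving along
edges, we see that the two horospheres at any vertex differ by a factor
$\ph^{2k}$. In each tiling the cusp rectangle is a grid of rectangles
$1\times1$, $1\times\frac12$ and $1\times\frac{\sqrt5}2$. One of its sides
is therefore an integer, whereas both sides become irrational on
multiplication by $\ph^{2k}$ with $k>0$. Hence $k=0$.

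In a tiled face, each closed horodisc lies in the union of the tiles at
its vertex. Inspection of the three tiles shows that two horodiscs meet
only if their vertices span a unit line. So the two tilings have the same
unit lines. These cut the face into triangles, chains $\Gamma_m$, and
pairs of chains with a common long line. In such a pair, the long line
joins the two corners of length $2$. The tilings thus agree on every face.

An interior plane of a tiling meets some face orthogonally along an
interior side, and is determined by that side. Hence the tilings agree.
This last step also deduces dimension four from dimension three.
\end{proof}

\section{Sections, regions and caps}\label{sec:regions}

Let $X$ be an entirely ideal right-angled polytope of dimension three or
four.

\begin{lemma}\label{lem:section}
Let $\pi$ be a unit spacelike vector. Suppose that some walls of $X$
orthogonal to $\pi$ cut out a polytope $\Sigma$ in $\pi^\perp$. Then
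$X\cap\pi^\perp=\Sigma$. Either $\Sigma$ is a facet of $X$, or it cuts $X$
into two right-angled polytopes.
\end{lemma}
\begin{proof}
For any other wall $n$, the projection $n-\ip n\pi\pi$ is zero or future
causal by (V2). Hence $|\ip n\pi|\ge1$, and $\ip\cdot n\le0$ on the whole
hyperplane.
\end{proof}

\begin{lemma}\label{lem:region}
Let $\mathcal G$ be a finite family of copies of $K$, or of $\CORE$,
according to the dimension. Suppose that for each marked facet of a
member, either its wall is a wall of $X$, or its hyperplane meets the
interior of $X$ and the reflected copy belongs to $\mathcal G$. Let $Y$ be
the union of the copies reached from one member by such reflections.
Then $Y$ is a right-angled polytope in $X$, and Lemma~\ref{lem:section}
applies to every facet of $Y$ that is not made of marked facets.
\end{lemma}
\begin{proof}
The reflections in the marked facets of one member generate a group. The
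images of that member fill a convex set $\Omega$, no two of whose facets
are adjacent. Our reflections never cross a wall of $X$. Hence $Y$ is the
intersection of $\Omega$ with the halfspaces of those walls of $X$ that
occur on its marked facets. Each remaining facet of $Y$ is cut out by
walls of $X$, so Lemma~\ref{lem:section} applies to it.

Let $n$ be a wall of $X$ but not of $Y$. By (V2), $\ip n\pi>0$ for some
wall $\pi$ of $Y$, which must belong to one of the remaining facets. As
$n-\ip n\pi\pi$ is zero or future causal, $\ip\cdot n\le0$ on $Y$.
\end{proof}

We call $Y$ a \emph{region}. Let $\Sigma$ be a facet of $Y$ made of $k$
special facets. Place a copy of $H$, or of $\HALF$, on each of them, all
on one side. These copies form a convex set of chambers for the group
generated by reflections in their marked facets. Their union is a
right-angled polytope, the \emph{cap} on $\Sigma$. By (V3), replacing the
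part of $X$ on either side of $\Sigma$ by the cap gives a right-angled
polytope. It is entirely ideal, since the finite vertices of $\Sigma$
remain interior points of edges.

\section{Heights in a facet}\label{sec:heights}

Fix a future vector $q\in\mathbb R^{3,1}$ with $\ip qq<-1$, and define the
\emph{height} $h(v)=-\ip qv$. A unit normal, or the corresponding face, is
\emph{high} if its height exceeds one, and \emph{low} otherwise. For a
nonzero future causal vector $v$,
\begin{equation}\label{eq:causal}
 h(v)>\sqrt{-\ip vv}.
\end{equation}
Let $x,y$ be independent future null vectors, and let the $n_i$ be
orthonormal and orthogonal to both. Expanding $\ip qq$ gives
\begin{equation}\label{eq:edge}
 h(x)h(y)>-\tfrac12\ip xy\Bigl(1+\sum_ih(n_i)^2\Bigr).
\end{equation}
Suppose that $n$ is low and that the outer halfspaces of $n,n'$ are
disjoint. Applying \eqref{eq:causal} to $n+n'$ gives
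\begin{equation}\label{eq:pair}
 h(n')>0,\ \tfrac12,\ 1\qquad\text{when}\qquad
 \ip n{n'}\le-2,\ -\sqrt5,\ -3,\quad\text{respectively}.
\end{equation}

\begin{lemma}\label{lem:heights}
The following hold for all copies of $K$ and $O$.
\begin{enumerate}
\item[(a)] If $A_k$ or $B_k$ is low, then $h(Q_k)>\frac12$ and
$S_k,T_k$ are high.
\item[(b)] If $A_3$ or $B_3$ is low, then $h(S_3)>h(A_1)$. If $A_3$ is
low, then $h(S_3)>h(S)$.
\item[(c)] If $h(B_1)\le h(A_1)$, then $S$ is high.
\item[(d)] If a face $W$ of $O$ has $h(W)<\frac12$ and is adjacent to a high
face $N$, then the opposite face $W^*$ is high.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is \eqref{eq:pair}. The vectors $A_3+S_3-A_1$, $B_3+S_3-A_1$,
$A_3+S_3-S$ and $S+B_1-A_1$ have square $3-2\sqrt5<-1$, and $3W^*+4W-N$ has
square $-16$. All are future directed, as one sees at the centers of $K$
and $O$. Apply \eqref{eq:causal}.
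\end{proof}

\begin{proposition}\label{prop:facet}
Let $F\subset\HH^3$ be entirely ideal and right-angled. Suppose that its
high faces are tiled and that the following conditions hold.
\begin{enumerate}
\item[(F1)] Adjacent high faces have the same horospheres at the ends of
their common edge.
\item[(F2)] If a plane $W$ meets a high face orthogonally along an interior
side, which is ordinary or separates two tiles $\kappa$, then
$|h(W)|<\frac12$.
\item[(F3)] Let $Z$ be the copy of $H$ or $K$ that has a given marked tile
as a face and lies on the same side as $F$. Then all high marked faces of
$Z$ are tiles.
\end{enumerate}
Then $F$ has a tiling that induces the given ones.
\end{proposition}

Here a face of $Z$ \emph{is a tile} if its wall is a wall of $F$ and it
belongs to the given tiling. We do not assume that the point represented
by $q$ lies in $F$.

The polyhedra $Z$ in (F3) are called \emph{germs}; they are not yet known
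to lie in $F$. If $H_k$ is a germ, so is the adjacent copy of $K$.
Conversely, by (F2), $H_k$ is a germ whenever $K$ is a germ,
$h(Q_k)>\frac12$, and one of $A_i,B_i$ with $i\ne k$ is high.

A unit normal is \emph{visible} if it is a wall of $F$, or if its plane
meets a high face orthogonally along an interior line. A wall of a germ
that meets one of its tiles in an ordinary side is visible. By (F2), a
visible normal of height at least $\frac12$ is a wall of $F$.

\section{Marked tiles do not conflict}\label{sec:conflict}

In this section and the next we assume (F1)--(F3). Our first aim is to
show that the high triangular faces of germs are also tiles.

\begin{lemma}\label{lem:opposite}
Let $A$ be a high face at a vertex $x$, and suppose that both faces
adjacent to $A$ at $x$ are high. If $h(x-A)\ge0$ or $h(x)\ge\ph$, then
their tiles along $A$ are both plain or both golden at $x$.
\end{lemma}
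\begin{proof}
Otherwise one face has a line on $x-A$, and the other has a line on
$\ell x-A$ with $\ell\in\{\ph,\sqrt5\}$. The two horocyclic arcs have equal
length, so by \eqref{eq:widths} both lines are interior. Thus
\[
 -\tfrac12<h(x-A),\qquad h(x-A)+(\ph-1)h(x)<\tfrac12 .
\]
This gives $h(x)<\ph$. If $h(x-A)\ge0$, then $h(x)>1$ and the second
inequality fails.
\end{proof}

\begin{lemma}\label{lem:golden}
The two tiles along an edge between high faces are never golden at the
same end.
\end{lemma}
\begin{proof}
Choose a counterexample for which the sum of the two heights is largest.
Label a germ so that one face is $A_1$ and the end is $x_3$. We shall use
the following observation. If $A_3$ and $S$ are high, then the corner of
$S$ at $x_2$ has length one and lies between unit lines, so the tile of
$S$ along $A_1$ is a triangle.

Suppose that the tile of $A_1$ is $\kappa$. The other face is then $S$, so
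$A_3$ is low. By Lemma~\ref{lem:heights}, $H_3$ is a germ and $S_3$ is a
wall of $F$ higher than $S$. If $h(A_2)<0$, then $h(x_1)<1$, while
$h(x_1)h(x_3)>1+h(S)^2>2$. Hence Lemma~\ref{lem:opposite} applies to $A_1$
at $x_3$. It shows that the edge $A_1\cap S_3$ is a counterexample with a
larger sum.

Both tiles are therefore $\tau$, and the other face is $S_3$. By symmetry
assume $h(A_1)\ge h(S_3)$. Then $A_3$ is high by
Lemma~\ref{lem:heights}(b). The germ of the second tile is the image of
$H_3$ under the reflection exchanging $A_1$ with $S_3$ and $B_1$ with $T_3$.
Since $T_3-S_3=B_1-A_1$, the inequality $h(B_1)>h(A_1)$ would make
$B_1\cap T_3$ a counterexample with a larger sum, by (F3). So
$h(B_1)\le h(A_1)$. Then $S$ is high, and its tile along $A_1$ is a
triangle. If $h(A_2)<0$, then
\[
 h(x_3)\ge h(B_1+A_2)>h(B_1+2A_2)>\sqrt3>\ph .
\]
Thus the tiles of $S$ and $S_3$ at $x_3$ contradict
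Lemma~\ref{lem:opposite}.
\end{proof}

From now on a prime denotes reflection in $B_2$.

\begin{lemma}\label{lem:easy}
Let $K$ be a germ with $A_2$ low and $h(A_1)\ge h(A_3)$. Suppose that the
triangles $S_3,T_3$ are tiles and that $B_2$ is not a wall of $F$. Let
$R=B_2+\ell y_3$ be the plane of the first line of $T_3$ beyond $B_2$ at
$y_3$.
\begin{enumerate}
\item[(a)] The normal $S_3'=u+B_2$ is high. No germ has a face with this
wall that is golden at $u$ and has a side on $T_3$.
\item[(b)] If $B_1$ and $R$ are high, then $K'$ is a germ.
\end{enumerate}
\end{lemma}
\begin{proof}
The normal $B_2$ is visible, so $|h(B_2)|<\frac12$. By \eqref{eq:ends} and
\eqref{eq:edge}, $h(u)^2\ge h(u)h(\bar u)>\ph^2$. Hence $u+B_2$ is high. A
face as in (a) would be a tile, contrary to Lemma~\ref{lem:opposite} for
$T_3$ at $u$.

In (b), $R$ is a wall of $F$. So is $T$, which is visible from $B_1$ and
has $h(T)>\frac12$ because $A_2$ is low. As $T+T_3=\ph y_3$, the corner of
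$R$ at $y_3$ is one golden segment. Lemma~\ref{lem:golden} gives $\ell=1$,
so $R=B_1'$. If the tile of $R$ along $T_3$ were $\kappa$, its germ would
contradict (a). It is therefore $\tau$, and its germ is $H_3'$. Hence $K'$
is a germ.
\end{proof}

\begin{lemma}\label{lem:three}
Let $K$ be a germ with $A_2,B_1$ low and $A_3,B_3$ high. Then one of
$B_2$, $B_2+u$ and $B_2+\ph^2u$ is a wall of $F$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:heights}(a), $H_1$ is a germ and $S_1,T_1$ are high walls
of $F$. Their corners at the vertex $A_3+T_1=B_3+S_1$ have length one. The
tiles in these corners are triangles, since a tile $\tau$ would be golden
at $x_1$ or $y_1$, contrary to Lemma~\ref{lem:golden}.

Suppose that $B_2$ is not a wall of $F$. The normals $B_3'$, $A_1'$, $A_3'$
and $S_3'$ have products $-3$, $-4$, $-6$ and $-3$ with $B_1$, so all are
high. Lemma~\ref{lem:easy}(b), with the indices $1,3$ exchanged, shows
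that $K'$ is a germ. Consider the tile next to its face $A_1'$ across $Q_3$.
If this tile is $\tau$, then $S_3'=B_2+u$ is visible and is a wall of $F$.

Otherwise the reflection $K''$ of $K'$ in $Q_3$ is a germ. This reflection
fixes $B_1$, so \eqref{eq:pair} shows that $A_3''$ and $S_1''$ are high and
that $h(Q_1'')>\frac12$. Hence $H_1''$ is a germ and $S_1''$ is a wall of
$F$. The reflection reverses the geodesic $A_2\cap B_2$, and
$\ip u{Q_3}=1$, $\ip{\bar u}{Q_3}=-\ph^2$. It therefore sends $\bar u$ to
$\ph^2u$, and $S_1''=B_2+\ph^2u$.
\end{proof}

\begin{lemma}\label{lem:complete}
\begin{enumerate}
\item[(a)] Two marked tiles never share a unit edge of $F$. Hence a high
triangular face of a germ is a tile if it is adjacent to a high marked
face of that germ.
\item[(b)] Every high triangular face of a germ $H$ is a tile.
\item[(c)] Every tile is a face of a germ, or of an octahedron all of whose
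high faces are tiles.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{lem:golden}, both tiles would be $\tau$, golden at
opposite ends. Let the first be the face $A_1$ of $H_3$, so that the second
lies on $S_3$, and assume $h(A_1)\ge h(S_3)$. Let $g$ be the half-turn that
exchanges the two tiles. Then $gK$ is a germ, and $g$ exchanges $A_2$ with
$B_1$. The edge $A_1\cap B_1$ is long, but it contains a unit side of a
marked face of $gH_3$ on $B_1$. So $B_1$ is low by (F3), and likewise $A_2$
is low. By Lemma~\ref{lem:heights}(b), $A_3$ and $B_3$ are high.

Since $gA_2$ is low, $gH_2$ is a germ and $gS_2$ is a high wall of $F$. It
passes through the end $u$ of the long edge $S_3\cap A_2$, where its
horosphere is $\ph^2u$. By Lemma~\ref{lem:three}, its corner there has
length $\ph^{-2}$, $2\ph^{-2}$ or $1+\ph^{-2}$. This contradicts
\eqref{eq:widths}.

(b) Label the germ $H_3$ so that $A_1$ is its highest marked face. Then
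$h(S_3)\ge h(T_3)$. By (a), it remains to treat the case where $S_3$ is a
tile and $T_3$ is a high wall of $F$. Suppose that the tile $\sigma$ of
$T_3$ along $S_3$ is marked. It is plain at the vertex $A_1+T_3$: otherwise
(F3) would make the tile of $A_1$ along $S_3$ golden at that vertex. So
$\sigma$ is the image of the face $A_1$ of $H_3$ under the reflection $g$
with normal $M=(A_1-T_3)/2$, and $gK$ is a germ. The roles of $K$ and $gK$
are symmetric. The reflection fixes $A_2$ and $B_1$. Both are low, since
$H_3$ and $gH_3$ have distinct overlapping marked faces on each of them.

Suppose that $B_3$ is high. Then $T$ is visible, and it is a wall of $F$
because $A_2$ is low. As in (a), $gS_2$ is a high wall through the end $y_3$
of the long edge $T_3\cap B_1$, with horosphere $\ph^2y_3$. Since
$T+T_3=\ph y_3$, its corner there has length $\ph^{-1}$, contrary to
\eqref{eq:widths}. Thus $B_3$ and $gB_3$ are low.

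The products of $M$ with $A_3,B_3,S_1,T_1$ are $\ph,\ph^{-1},1,0$. Using
\eqref{eq:gram} and \eqref{eq:gramG} we obtain
\[
 \ip{B_1+B_3}{A_2+gA_3}=-8,\qquad gT_1=T_1,\qquad S_1+gS_1=\ph\bar u .
\]
The first identity and \eqref{eq:edge} show that $gA_3$ is high, and by
symmetry so is $A_3$. Hence $H_1$ and $gH_1$ are germs, $S_1$ and $gS_1$ are
tiles by (a), and $T_1$ is a high wall of $F$. Its corner at $\bar u$ has
length $\ph$. So its tile along one of $S_1,gS_1$, say along $S_1$, is
$\kappa$. This tile is golden at $A_3+T_1$. By (F3), the tile of $A_3$ along
$S_1$ is golden there too. But that tile is a face of $H_1$ and is plain
there.

(c) Consider the octahedron on a triangular tile. Its faces correspond to
the vertices of a cube, on which height is affine, so its high faces are
connected under adjacency. If they are not all tiles, a path of triangular
tiles leads to an edge shared with a marked tile. The germ of that tile has
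the last triangle as a face. By (F3) and (b) it has each preceding triangle
as a face as well.
\end{proof}

From now on the octahedra in (c) also count as germs.

\section{Reflecting a germ}\label{sec:reflect}

\begin{lemma}\label{lem:visible}
The six walls $A_i,B_i$ of a germ $K$ are visible. If $A_2,B_2$ are low and
$h(A_1)\ge h(A_3)$, then $S_3$ and $T_3$ are tiles.
\end{lemma}
\begin{proof}
If one of $A_2,B_2$ is high, both are visible. It therefore suffices to
prove the second assertion. There $A_1$ or $B_1$ is high. We have
$h(Q_3)\ge h(Q_1)$ and $h(Q_1+Q_3)>1$, so $h(Q_3)>\frac12$ and $H_3$ is a
germ. Also $h(x_3)^2\ge h(x_3)h(x_1)>1$, and likewise $h(y_3)>1$. Hence
$S_3$ and $T_3$ are high, and Lemma~\ref{lem:complete}(b) applies.
\end{proof}

\begin{lemma}\label{lem:reflect}
If $K$ is a germ and $B_2$ is not a wall of $F$, then $K'$ is a germ.
\end{lemma}
\begin{proof}
If $A_2$ is high, the tile across the base of its quadrilateral is a face
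of $K'$. So by Lemma~\ref{lem:visible} we may assume the hypotheses of
Lemma~\ref{lem:easy}, with $h(y_3)>1$. Suppose that $K'$ is not a germ. If
$\ell>1$, then $h(R)>\ph-\frac12>1$. Hence Lemma~\ref{lem:easy}(b) gives
\begin{equation}\label{eq:alternative}
 B_1=y_3-B_2\text{ is low},\qquad\text{or}\qquad
 \ell=1\text{ and }B_1'=y_3+B_2\text{ is low}.
\end{equation}
In both cases $h(y_3)<\frac32$. We shall obtain a contradiction at the
other end $\bar u$ of the geodesic $A_2\cap B_2$.

\paragraph{The horosphere at the other end.}
The normals $Q_1$ and $T_1$ are orthogonal to $B_2$. So
\eqref{eq:alternative} and \eqref{eq:pair} show that $h(Q_1)>\frac12$ and
that $T_1$ is high. Lemma~\ref{lem:heights}(d), for the face $B_2$ of the
octahedron containing $H_1$, shows that $A_3$ is high. Thus $H_1$ is a germ
and $T_1$ is a tile. Put
\[
 z=\ph^{-2}\bar u,\qquad W_r=B_2+rz .
\]
By \eqref{eq:ends}, the horospheres $u,y_3,z$ touch pairwise. So
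$h(z)>\frac23$ and $h(W_r)>\frac23r-\frac12$. The face $T_1$ uses the
horosphere $\bar u$ and has a line on $B_2$. By \eqref{eq:widths},
\begin{equation}\label{eq:forbidden}
 T_1\text{ has no line on }W_r\qquad\text{if }0<r<\ph^3,\ r\ne\ph^2 .
\end{equation}
For these $r$, the normal $W_r$ is not a wall of $F$. If also
$r\ge\frac32$, it is not even visible.

\paragraph{Germs with the horosphere $z$.}
Let $j\in\{0,1\}$ and $|h(W_j)|<\frac12$. Let $Z$ be a germ with a
triangular face whose wall is $-W_j$ and which has the horosphere $z$ at one
vertex. Suppose that the face of $Z$ across the opposite side is a tile. We
claim that $Z$ is plain at $z$ and that $W_{j+1}$ is visible. By
\eqref{eq:forbidden}, this forces $j=0$.

Suppose that $Z$ is golden at $z$. Let $\tilde K$ be $Z$ or the germ
adjacent to it, labelled so that $z=\tilde x_3$. If $Z=\tilde H_3$, then
$\tilde S_3=-W_j$ is low. So $\tilde A_3$ is high, and $\tilde S=W_{j+\ph}$
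is visible. If $Z=\tilde K$, then $h(\tilde S)<\frac12$. So $\tilde B_1$ is
high, and there is a germ across $\tilde Q_3$. If it is $\tilde H_3$, then
$\tilde T_3$ is high by \eqref{eq:pair}, hence a tile, and
$\tilde S_3=W_{j+\ph}$ is visible. If it is the mirror image of $\tilde K$,
then the image of $\tilde A_3$ has product $-2\sqrt5$ with $\tilde S$ and is
high, and the image $W_{j+\sqrt5}$ of $\tilde S$ is visible.

By \eqref{eq:forbidden}, the visible normal must in each case be
$W_{\ph^2}$, which is high. By Lemma~\ref{lem:complete} the triangle on it
is a tile. Its horosphere $z$ differs from the horosphere $\bar u$ of the
adjacent face $T_1$, contrary to (F1).

So $Z$ is plain at $z$, and $W_{j+1}$ is one of its walls. If $Z$ is a copy
of $H$, this wall is visible by Lemma~\ref{lem:visible}. If $Z$ is an
octahedron, its face opposite to $-W_j$ is a tile by
Lemma~\ref{lem:heights}(d), and is adjacent to $W_{j+1}$. The claim follows.

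\paragraph{The first germ beyond $B_2$.}
Let $Z_0$ be a germ of the tile of $T_3$ across the line $uy_3$. Its face on
$B_2$ is plain at $u$, by Lemma~\ref{lem:easy}(a). That face is also plain
at $y_3$, since otherwise $Z_0=H_3'$. It is therefore the triangle
$uy_3z$. By the claim, $W_1$ is visible. It is not a wall of $F$, so
$0<h(W_1)<\frac12$ and $h(B_2)<0$. Thus $B_1$ is high, and the second
alternative of \eqref{eq:alternative} holds.

Suppose that $Z_0$ is a copy of $H$. Its face on $T_3$ is then $\tau$, and
is plain at $y_3$ because $\ell=1$. So $Z_0=\tilde H_3$ for a germ with
\[
 \tilde S_3=-B_2,\qquad\tilde A_2=A_2,\qquad\tilde B_1=B_1',\qquad
 \tilde B_2=W_1,\qquad\tilde u=z .
\]
As $\tilde S_3$ is low, $\tilde A_3$ and $\tilde B_3$ are high. By
Lemma~\ref{lem:three}, one of $W_1$, $W_2$ and $W_{1+\ph^2}$ is a wall of
$F$, contrary to \eqref{eq:forbidden}. Hence $Z_0$ is the octahedron
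containing $H_3'$. Its faces $S_3'$ and $A_1'$ are tiles.

\paragraph{The second germ.}
Let $g$ be the reflection of $Z_0$ exchanging the faces $-B_2$ and $W_1$. It
exchanges $T_3$ with $A_1'$. It fixes $z$, $A_2$ and $B_1'$, and hence also
$T_1=\ph^2z-A_2$. Let $Z_1$ be a germ of the tile of $A_1'$ across $W_1$,
and let $\omega$ be its face on $W_1$. This face has a unit side with ends
$gu$ and $gy_3$. By the claim, it is not a triangle.

If $\omega$ is golden at $gu$, then $Z_1$ has a face golden at $gu$ with the
high wall $gu+W_1=S_3'+2W_1$. This contradicts Lemma~\ref{lem:opposite} for
$A_1'$ at $gu$. That lemma applies because $gu-A_1'=A_2$, and $h(A_2)>0$
since $B_1'$ is low.

So $Z_1=gH_3$, and $gK$ is a germ. The products of $gB_3$ and $gQ_1$ with
$B_1'$ are $-3$ and $-\sqrt5$. Hence $gB_3$ is high, $h(gQ_1)>\frac12$, and
$gH_1$ is a germ. Its triangle on $T_1$ is a tile with a side on $W_1$. This
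contradicts \eqref{eq:forbidden}.
\end{proof}

\section{Facets without marked tiles}\label{sec:pure}

We begin with an angle count. Let $A$ be a plane and put
$\mu^2=h(A)^2-\ip qq>1+h(A)^2$. Seen from the projection of $q$ to $A$, the
arc cut off by a normal $N\perp A$ has half-angle $\theta(N)$, where
$\cot\theta(N)=h(N)/\mu$. The half-angles of the sides of an ideal polygon
add up to $\pi$. A low side has $\theta>\pi/4$. In particular, an ideal
polygon with only low sides is a triangle.

\begin{lemma}\label{lem:pure}
If the high faces of $F$ are tiled by triangles and satisfy \textup{(F1)},
then $F$ has a tiling that induces the given ones.
\end{lemma}
\begin{proof}
We use induction on the number of faces. A \emph{low triangle} is a triple
of mutually tangent low walls of $F$. A \emph{low rhombus} is a quadruple of
low walls with the Gram matrix of $A_1,A_2,B_1,B_2$. By
Lemma~\ref{lem:section}, each determines a face or a section of $F$.

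\paragraph{Reductions.}
If a low triangle does not bound a face, cut along it, tile both pieces by
induction, and glue. On each side of a low rhombus there are at least two
further faces, one at each of its ideal vertices. If there are only two,
both pass through the end of the edge $A_1\cap B_1$, and this side is a copy
of $H$. If neither side is a copy of $H$, replace each in turn by $H$ and
apply induction. The tile containing the two new triangles is that copy of
$H$ or the octahedron containing it. Cut along the rhombus and glue the two
decompositions, merging two halves if they meet.

We may therefore assume that every low triangle or rhombus has a
\emph{lid}: a single face, or the two triangles of a copy of $H$.

\paragraph{A component not contained in a lid.}
Suppose that some component $U$ of the high faces, under adjacency along
edges, is not contained in a lid. By (F1), its tiles are faces of one
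tessellation of $\HH^3$ by octahedra. The faces in $U$ and their neighbors
lie in planes of this tessellation. Reflections preserve the normals of an
octahedron modulo twice their lattice. The planes thus form two classes,
with odd products within a class and even products between classes. The
neighbors of $U$ are low. By \eqref{eq:pair}, two of them are tangent if
they are in the same class, and have product $0$ or $-2$ otherwise.

Let $N$ be a face neither in $U$ nor adjacent to it. The neighbors of $U$
separate $U$ from $N$ in the planar adjacency graph of the faces. Hence some
simple closed curve separates $U$ from $N$ and runs through distinct
neighbors of $U$, passing from each to the next through a common edge or
vertex. Choose it with the fewest faces.

Nonconsecutive faces on the curve are not adjacent. Otherwise an arc across
their edge would split the curve into two shorter ones, one of which still
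separates. The same shortcut shows that they are not tangent. Here the
curve cannot already pass through their common vertex, for this would
produce nonconsecutive adjacent faces. A curve through only two faces, or
through three faces at one vertex, separates no faces. So the curve runs
through a low triangle or a low rhombus, and $N$ belongs to its lid.

The lid lies in planes of the tessellation. To see this, put a point of
tangency at infinity. The vertical planes of the tessellation then form the
integer grid. Its other planes are hemispheres of diameter at most one, with
equality only over the unit segments of the grid. A third wall of the
triangle or rhombus has diameter equal to the distance between the two
vertical walls. Both numbers are therefore one, and the walls of the lid
belong to an octahedron with a vertex at infinity.

Thus $F$ is a union of octahedra. High faces outside $U$ are triangles in
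lids, so this tiling induces the given ones.

\paragraph{Every high face lies in a lid.}
Each high face is now either \emph{isolated}, meaning a triangle with three
low neighbors, or a \emph{top}, meaning one of two high triangles over a low
rhombus. If all faces are triangles, then $F\cong O$. Otherwise let $A=A_1$
be a face with at least four sides. It is low. We apply the angle count
to it.

Let $N$ be an isolated neighbor of $A$. Its vertices on $A$ have height at
most $1+h(A)$. So \eqref{eq:edge} gives $h(N)^2<2h(A)<\mu^2$, and
$\theta(N)>\pi/4$.

Let $S_3$ be a top adjacent to $A$, over the low rhombus $A_1,A_2,B_1,B_2$.
Call the adjacent side $B_1$ of $A$ its \emph{partner}. Put
$\bar S_3=x_3-S_3$. The vector $B_1+B_2+2\bar S_3$ has square $-4$, so
\begin{equation}\label{eq:bottom}
 h(B_1)+2h(\bar S_3)>1 .
\end{equation}
In particular $h(\bar S_3)>0$. As $S_3,B_1,\bar S_3$ bound an ideal triangle
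in the plane $A$, we get $\theta(S_3)+\theta(B_1)>\pi/2$.

These bounds show that some side of $A$ is a top, that all such sides have
the same partner, and that there is at most one further side. Thus $A$ has
exactly four sides $S_3,B_1,S_2,N$. Here $S_2$ is a top over a second low
rhombus $A_1,A_3,B_1,B_3$, and $N$ is low or isolated. Put
$\psi=\pi/2-\theta=\arctan(h/\mu)$. Comparing the angle sums of $A$ and of
the two ideal triangles gives
\[
 \psi(N)=\psi(B_1)+\psi(\bar S_2)+\psi(\bar S_3).
\]
All terms on the right are positive, since $h(B_1)>0$ by \eqref{eq:pair}.
Subadditivity of the arctangent and \eqref{eq:bottom} now yield
$h(N)\ge h(B_1)+h(\bar S_2)+h(\bar S_3)>1$.

So $N$ is isolated, and its neighbors $A_1,A_2,A_3$ are mutually tangent.
The two rhombi show that $B_i-A_i$ is independent of $i$. Hence the six low
walls $A_i,B_i$ are those of a copy of $K$. They contain two low triangles
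and three low rhombi. The lids of these supply all the other walls of $G$;
they lie on the correct side because $\ip{x_k-S_k}{A_k}>0$. By (V2), $F=G$.
Its high faces are triangles, so its tiling has the required property.
\end{proof}

\section{Tiling a facet}\label{sec:facet}

\begin{proof}[Proof of Proposition~\ref{prop:facet}]
We use induction on the number of tiles $\kappa$. If there is none, there is
no marked tile, and Lemma~\ref{lem:pure} applies. Otherwise
Lemmas~\ref{lem:visible} and~\ref{lem:reflect} allow us to apply
Lemma~\ref{lem:region} to the germs of type $K$. We obtain a region
$Y\subset F$. Its quadrilaterals $\kappa$ on high faces of $F$ are tiles,
by (F3).

Let $\Sigma$ be a face of $Y$ made of triangles or of rhombi. If it has more
than one piece, it is adjacent to a high face of $F$. For triangles this
follows from the angle count. For rhombi, choose one with an interior side
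whose outward normal has height at most zero. The opposite side is visible
and has height greater than $\sqrt2$.

If $\Sigma$ is a high face of $F$, it is made of triangles, and
Lemma~\ref{lem:rational} shows that they form the given tiling. Suppose that
$\Sigma$ is not a face of $F$, and let $X$ be the part of $F$ beyond it. Put
$\hat X=X$ if $\Sigma$ is made of triangles. Otherwise let $\hat X$ be the
union of $X$ with the cap on $\Sigma$.

The plane of $\Sigma$ cuts no tile. We tile the high faces of $\hat X$ by the
old tiles in $X$, together with the triangles of $\Sigma$ or the faces of the
cap. Two tiles $\tau$ meeting along $\Sigma$ are merged into a triangle.
Condition (F1) is clear. Condition (F2) holds because new interior lines lie
on interior planes of $Y$, which are visible.

We check (F3). The old tiles along the high sides of one rhombus of $\Sigma$
are faces of one germ. So they are all merged or all retained, and (F3) holds
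for the halves in the cap. The high marked faces of an old germ are connected
by two moves: crossing a long edge, and passing from $A$ to $x-A$ at a golden
vertex $x$. The plane of $\Sigma$ contains no edge of $F$, so the first move
does not cross it. If the second move crossed it, that plane would cut the
corners of length one in the other two faces at $x$. One of those faces is
high, since their heights add up to at least $\ph h(x)>2$, and so the plane
would cut a tile. Thus (F3) persists.

By induction $\hat X$ has a tiling inducing these tilings of its faces. If
$\Sigma$ is made of triangles, it is a single triangle or has a high
neighbor. By Lemma~\ref{lem:rational}, the tiling of $\hat X$ matches $Y$
along $\Sigma$.

If $\Sigma$ is made of rhombi, consider the faces of the cap that are made of
triangles. They are connected under adjacency. Either they are two single
triangles, or one of them is adjacent to a high face crossing $\Sigma$. By
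Lemma~\ref{lem:rational}, all receive their natural triangulations. The tile
containing the two triangles of a half in the cap is therefore that half, or
the octahedron containing it. Cutting along $\Sigma$ again gives a
decomposition of $X$ that matches $Y$. Together with $Y$, these
decompositions tile $F$.
\end{proof}

\section{The farthest interior wall cuts the polytope}\label{sec:cut}

Let $P\subset\HH^4$ be entirely ideal and right-angled. We call $P$
\emph{reducible} in either of two cases:
\begin{enumerate}
\item[(R1)] a hyperplane cuts $P$ into two entirely ideal right-angled
polytopes;
\item[(R2)] a region in $P$ has a facet $\Sigma$ made of special facets, and
the part of $P$ beyond $\Sigma$ is not the cap.
\end{enumerate}
Choose a unit vector $p$ in the interior of $P$ such that the heights
$f(n)=-\ip pn$ of its walls are distinct. Suppose that $P$ is \emph{tiled
above} $t\ge0$. This means that the facets of height greater than $t$ are
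tiled, and that the tilings agree on common ridges. A hyperplane is
\emph{essential} if it meets a tiled facet orthogonally along an interior
two-face, which is ordinary or separates two copies of $K$.

\begin{lemma}\label{lem:propagate}
Let $s\ge t$, and suppose that $|f(\pi)|\le s$ for the normal $\pi$ of every
essential hyperplane. If one marked facet of height greater than $s$ of a
block is a tile, then all such facets are tiles.
\end{lemma}
\begin{proof}
The adjacency graph of the marked facets is the edge graph of a cuboctahedron
for $\HALF$, and of a rectified 24-cell for $\CORE$. Height is an affine
function on its vertices. So the marked facets of height greater than $s$ are
connected. If one of them is a tile, the wall of an adjacent one is not
essential, and is therefore the wall of a tiled facet of $P$. The tile in that
facet is determined by the common marked face.
\end{proof}

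\begin{lemma}\label{lem:cut}
If an essential hyperplane has $|f(\pi)|\ge t/2$, then $P$ is reducible.
\end{lemma}
\begin{proof}
Choose an essential hyperplane $\Pi$ with $\eta=|f(\pi)|$ maximal, and orient
its normal so that $f(\pi)=-\eta$. Call a normal \emph{distant} if its height
exceeds $2\eta$. A distant wall through an ordinary face of a tile is the wall
of a tiled facet of $P$. Lemma~\ref{lem:propagate} applies with $s=2\eta$.

Let $\pi,n,n'$ be walls of a polytope. If $\ip n\pi\le-2$, then $n$ is
distant, because $n-\ip n\pi\pi$ has positive height. If the three walls are
mutually tangent, then $f(n+\pi)f(n'+\pi)\ge1+\eta^2$, as in \eqref{eq:edge}.
So one of $n,n'$ is distant.

Consider a block having $\pi$ as a wall, other than a half-cell with its
special facet on $\Pi$. Call it \emph{standing} if it is a 24-cell whose
distant facets are tiles, or a half-cell or core whose distant marked facets
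are tiles. There are finitely many standing blocks. We shall cover a section
of $P$ by their facets on $\Pi$.

\paragraph{Constructing a standing block.}
Let $Z$ be a copy of $O$, $H$, $K$ or $D$ in a hyperplane $W\perp\pi$, with
$\pi$ as a wall. If $Z$ is a copy of $H$, assume that this wall is ordinary.
Choose distant \emph{test faces} of $Z$ as follows. For $O$, take the face
opposite to $\pi$ and two faces tangent to $\pi$. For $H$ or $K$, take one
marked face. For $D$, take the opposite face. The criteria above show that
these choices are possible.

Suppose that each test face is a face of a tile in its own wall, and that
these tiles lie on one side of $W$. We claim that $Z$ is a facet of a standing
block on that side. If one of the tiles is marked, the block it determines has
$Z$ as a facet and is standing by Lemma~\ref{lem:propagate}.

Otherwise $Z$ and the three tiles are octahedral facets of one 24-cell. The
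distant facets of this cell are connected. Among those that are tiles, let
$\mathcal V$ be the component containing our three. If the cell is not
standing, some $X\in\mathcal V$ shares a triangle with a marked tile in a
distant wall.

If that tile were a copy of $K$, its core would have $X$ as a facet. By
Lemma~\ref{lem:propagate}, all tiles adjacent to $X$ in distant walls would be
copies of $K$. But $X$ has a neighbor in $\mathcal V$. So the tile is a copy
of $H$, and determines a half of our cell containing $X$. By
Lemma~\ref{lem:propagate}, no member of $\mathcal V$ is cut by the special
hyperplane of this half. All members therefore contain its apex. The only
vertex common to our three tiles lies in $Z$. Hence $Z$ is a facet of this
half-cell, which is standing. The claim follows.

\paragraph{Passing to a neighbor.}
Since $\Pi$ is essential, some tile has $\pi$ as a wall and satisfies the
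hypotheses of the claim. This gives a first standing block.

Let $Z$ be a facet of a standing block, with wall $W\perp\pi$. The facets of
the block that meet $Z$ in its test faces are tiles. This is immediate, except
for the octahedral facets of a half-cell. For those, note that a tile having a
triangular face with two triangular neighbors is an octahedron. So a distant
octahedral facet is a tile if three of its neighbors that form a path are
tiles. Up to symmetry, $\pi$ corresponds to $r=e_1+e_2$ or $r=e_2+e_3$. In
both cases $e_1-e_2$ has the path of distant marked neighbors
\[
 -e_2+e_4,\qquad-e_2-e_3,\qquad-e_2-e_4 .
\]
In the first case no other octahedral facet is needed. In the second,
$e_1-e_2$ and $e_1-e_3$ are distant and symmetric, and $e_1\pm e_4$ has the
path $-e_2\pm e_4$, $-e_3\pm e_4$, $e_1-e_3$.

If $W$ is not a wall of $P$, the test faces are interior to tiled facets. They
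are then also faces of tiles on the other side of $W$. Thus either $W$ is a
wall of $P$, or it meets the interior of $P$ and $Z$ is shared with a standing
block on the other side. Let $\mathcal B$ be the family of blocks reached in
this way from the first one.

\paragraph{The hyperplane is special.}
Suppose that $\Pi$ separates two copies of $K$ along a rhombus. The members of
$\mathcal B$ are then cores with a special facet on $\Pi$. Their marked walls
not orthogonal to $\pi$ have product at most $-\sqrt5$ with it, and so are
walls of $P$. Lemma~\ref{lem:region} gives a region with a facet on $\Pi$. The
copy of $K$ on the other side has cusp width $\sqrt5/2$ transverse to $\Pi$,
whereas the cap has width $1/2$. Thus (R2) holds.

\paragraph{The hyperplane is ordinary.}
Now all facets on $\Pi$ of members of $\mathcal B$ are ordinary. Let
$\mathcal S$ be the set of walls of $P$ that are orthogonal to $\pi$ and occur
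in these members. It is nonempty, since $\mathcal B$ is finite.

Fix $W\in\mathcal S$. The two-faces of members of $\mathcal B$ in $W\cap\Pi$
are finitely many copies of $\Delta,\tau,\kappa$. Each of their sides either
lies on another wall in $\mathcal S$, or is shared with another such face on
its other side. Special sides are always shared. A side on a wall in
$\mathcal S$ therefore extends to a complete geodesic. At each end of it, after
crossing finitely many faces, we reach a tangent wall in $\mathcal S$. The arcs
cut off by these walls have disjoint interiors and leave no gaps, so the walls
bound an ideal polygon.

By (V1) and (V2), the set cut out by $\mathcal S$ in $\Pi$ has only ideal
polygons as faces. It is thus an entirely ideal polyhedron, and
Lemma~\ref{lem:section} gives (R1).
\end{proof}

\section{Recognizing and assembling the pieces}\label{sec:recognition}

\begin{proposition}\label{prop:irreducible}
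If $P$ is not reducible, then it is isometric to $\CELL$ or $\EXC$.
\end{proposition}
\begin{proof}
We tile the facets in decreasing order of height. Suppose that $F$ is the next
facet, so that $P$ is tiled above $t=f(F)$. Put
\[
 q=\frac{p+tF}{t}\in F^\perp,\qquad\text{so that}\qquad\ip qq=-1-t^{-2}.
\]
For $n\perp F$ we have $h(n)=f(n)/t$. The high faces of $F$ are therefore
exactly its ridges with the tiled facets. Condition (F1) holds because those
facets agree on their common ridges. Lemma~\ref{lem:cut} gives (F2), and
Lemma~\ref{lem:propagate} with $s=t$ gives (F3). Proposition~\ref{prop:facet}
now tiles $F$ compatibly with the earlier facets.

In the end $P$ is tiled above $0$. By Lemma~\ref{lem:cut} there is no essential
hyperplane, so every facet is $O$ or $G$. If all are octahedra, match one with a
facet of $\CELL$ and pass successively across triangles. All walls of $\CELL$
are then walls of $P$, and $P=\CELL$ by (V2).

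Otherwise match a tile $K$ with a facet of $\CORE$. The argument of
Lemma~\ref{lem:propagate} now applies with no restriction on height. It shows
that all marked facets of this core and of its $24$ attached half-cells are
tiles. Their ordinary faces lie on walls of $P$. Hence all walls of $\EXC$ are
walls of $P$, and $P=\EXC$.
\end{proof}

The polytope $\EXC$ has $96$ facets $G$, each with twelve vertices, and
$24+24\cdot6=168$ facets $O$. Six facets meet at each vertex, so $f_0=360$ and
$f_3=264$. The volume formula gives
\begin{equation}\label{eq:volumes}
 \Vol(\EXC)=25\cdot\frac{4\pi^2}3,\qquad
 \Vol(\CORE)=\Vol(\EXC)-24\Vol(\HALF)=13\cdot\frac{4\pi^2}3 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:tiling}]
Section~\ref{sec:tilings} gives uniqueness, and shows that a tiled polytope is
entirely ideal and right-angled. We prove existence by induction on the volume,
which is a multiple of $\pi^2/3$. By Proposition~\ref{prop:irreducible}, we may
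assume that $P$ is reducible. In case (R1) both pieces are tiled, and the
tilings agree on the common facet by Lemma~\ref{lem:unique}.

In case (R2), let $\Sigma$ consist of $k$ special facets. Let $P^+$ be the part
of $P$ containing the region, and $P^-$ the other part. As $P^+$ contains $k$
cores, replacing it by the cap decreases the volume. The resulting polytope is
therefore tiled. By Lemma~\ref{lem:unique}, the facets of the cap that are made
of octahedra receive their natural tilings. At the apex of each half-cell of
the cap there is thus a single block, with six octahedral facets at that
vertex. This block is the half-cell or the 24-cell containing it. Cutting along
$\Sigma$ decomposes $P^-$ into blocks, $k$ of which have the pieces of $\Sigma$
as facets.

Since $P^-$ is not a cap, its volume exceeds $k\Vol(\HALF)$. So replacing $P^-$
by the cap also decreases the volume, and the same argument decomposes $P^+$.
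Join the two decompositions along $\Sigma$, merging any two half-cells that
meet there. This tiles $P$.
\end{proof}

\section{Volumes and attainment}\label{sec:volumes}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
Let the tiling of $P$ contain $n_{\CELL}$ cells, $n_{\HALF}$ half-cells and
$n_{\CORE}$ cores. By \eqref{eq:volumes},
\[
 \Vol(P)=\frac{4\pi^2}3\,n,\qquad
 n=n_{\CELL}+\tfrac12n_{\HALF}+13\,n_{\CORE}.
\]
The $n_{\HALF}+24n_{\CORE}$ special facets are matched in pairs. So $n_{\HALF}$
is even and $n$ is an integer. Every positive integer occurs: by (V3), we may
glue $n$ cells in a row, using opposite facets of each intermediate cell.

If a core occurs, it meets $24$ distinct blocks along its special facets. Then
$n\ge13+12=25$, with equality only for $\EXC$. If no core occurs, there is no
half-cell either, and $P$ is a convex union of cells of the tessellation by
$\CELL$.

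For $n=3$, one cell is adjacent to the other two. The union is convex exactly
when the two gluing facets are not adjacent. Their vectors $r$ then have dot
product $0$, $-1$ or $-2$, and each value gives one orbit of pairs under the
symmetries of $\CELL$. The three polytopes are not isometric, by uniqueness of
the tiling.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arithmetic}]
If no core occurs, the reflection group is conjugate to a subgroup of
$\mathrm O(4,1;\mathbb Z)$ of finite covolume, and is arithmetic.

If a core occurs, some facet contains a tile $K$. It then contains a tile $H$
adjacent to a tile $K$, at the end of the geodesic through a compact edge. At a
vertex of their common rhombus, the cusp rectangle of the facet has an integer
side $m$ and a side $\ell=\alpha+\beta\sqrt5$, with $\alpha,\beta$ positive and
rational. Let $A,A^*$ and $B,B^*$ be the opposite pairs of walls at distances
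$\ell$ and $m$. For a wall $N$ not through this vertex,
\[
 \frac{\ip N{A+A^*}^2}{\ip N{B+B^*}^2}=\frac{\ell^2}{m^2}\notin\mathbb Q .
\]
Since $\ip A{A^*}=\ip B{B^*}=-1$, the numerator and the denominator are integer
combinations of cyclic products of entries of the Gram matrix. For a
noncocompact arithmetic reflection group all these products are rational, by
Vinberg's criterion~\cite{V67}. Hence the group is not arithmetic. The last
assertion follows from Theorem~\ref{thm:spectrum}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADFKW} D. Allcock, P. Devlin, A. Felikson, A. Kontorovich and
I. Whitehead, \emph{Arithmetic polyhedra}, arXiv:2609.05349 (2026).
\bibitem{GPS} M. Gromov and I. Piatetski-Shapiro, \emph{Non-arithmetic groups
in Lobachevsky spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{66}
(1988), 93--103.
\bibitem{K1} A. Kolpakov, \emph{On the optimality of the ideal right-angled
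24-cell}, Algebr. Geom. Topol. \textbf{12} (2012), 1941--1960.
\bibitem{K2} A. Kolpakov, \emph{On the second smallest ideal right-angled
hyperbolic four-polytope}, arXiv:2611.00118 (2026).
\bibitem{K3} A. Kolpakov, \emph{Sharp dimension bounds for right-angled
hyperbolic polytopes}, arXiv:2610.38900 (2026).
\bibitem{Mark} A. Mark, \emph{Reflection groups of the quadratic form
$-px_0^2+x_1^2+\dots+x_n^2$}, arXiv:1207.4822 (2012).
\bibitem{Penner} R. C. Penner, \emph{The decorated Teichm\"uller space of
punctured surfaces}, Comm. Math. Phys. \textbf{113} (1987), 299--339.
\bibitem{V67} E. B. Vinberg, \emph{Discrete groups generated by reflections in
Lobachevskii spaces}, Mat. Sb. \textbf{72} (1967), 471--488.
\bibitem{V85} E. B. Vinberg, \emph{Hyperbolic reflection groups}, Russian Math.
Surveys \textbf{40} (1985), no.~1, 31--75.
\bibitem{V15} E. B. Vinberg, \emph{Non-arithmetic hyperbolic reflection groups
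in higher dimensions}, Mosc. Math. J. \textbf{15} (2015), 593--602.
\end{thebibliography}
\end{document}
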